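\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\bb}{\mathfrak b}
\newcommand{\af}{\mathfrak a}
\newcommand{\torus}{\mathfrak t}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
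\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\Hss}{\mathcal H^{\mathrm{ss}}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\tE}{\widetilde E}
\newcommand{\tS}{\widetilde\Sigma}

\begin{document}

\title{Quantisation commutes with reduction on surfaces:\\ a Verlinde formula for noncompact real groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that quantisation commutes with reduction for moduli spaces of flat $G$-connections on a surface, where $G$ is a noncompact real form of a simple complex group. The surface is either closed, or has punctures labelled by discrete series representations of $G$. We show that the $\Spin^c$-quantisation of such a moduli space has no higher cohomology, at any level $k\geq0$. If $\pi_1(G)$ is torsion-free, which can always be arranged by passing to a finite cover, we compute its graded dimension by a Verlinde formula. In this formula, Weyl's characters are replaced by deformations of Harish-Chandra's discrete series characters. The proof transfers the problem to the stack of bundles for a maximal compact subgroup. Its main step is a vanishing theorem on that stack.
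\end{abstract}

\tableofcontents

\section*{Introduction}

The Guillemin--Sternberg principle that `quantisation commutes with reduction' is a theorem for compact groups \cite{Me,Pa}. It has been carried further in two directions. Hochs \cite{Ho} proved it at discrete series representations of a noncompact semisimple group $G$, for cocompact actions with strongly elliptic momentum map, by passing to a maximal compact subgroup $K$. In the other direction, the group is the gauge group of a surface, with compact structure group. The reduced spaces are then moduli spaces of flat connections, and the principle leads to the Verlinde formula \cite{MW,Te2}.

In this paper, we take both steps at once. Let $\Sigma$ be a compact Riemann surface of genus $g$ with $n$ marked points. Fix a level $k$, and label the points by Harish-Chandra parameters $\lambda_1,\dots,\lambda_n$ of that level. They determine conjugacy classes $C_j\subset G$ with compact centralisers. The reduced space is the character variety
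\begin{equation}\label{eq M}
M=\Bigl\{(a,b,c)\in G^{g}\times G^g\times\textstyle\prod_jC_j;\ \prod_i[a_i,b_i]\prod_jc_j=1\Bigr\}/\!\!/\,G,
\end{equation}
the phase space of Chern--Simons theory with gauge group $G$. It is usually noncompact. As a moduli space of Higgs bundles it has a complex structure and a circle action, so its quantisation is a graded vector space. Our result, Theorem \ref{thm main}, says that this quantisation can be computed before reduction, that it is concentrated in cohomological degree zero, and that its graded dimension is a finite sum
\[
\sum_t\left(\frac{\det H_q(t)}{|\Delta_K(t)|^2\,\det_{\p}(1-qt)}\right)^{g-1}\prod_{j=1}^n\Theta_{\lambda_j}(t;q).
\]
Here $t$ runs over the solutions of an explicit equation on a maximal torus of $K$, and $\Theta_\lambda(t;1)$ is the character of the discrete series representation with parameter $\lambda$. The last assertion requires $\pi_1(G)$ to be torsion-free, just as the usual Verlinde formula is stated for simply connected groups. For closed surfaces, $G$ need not have a discrete series. We do not construct an inner product on the quantisation, or an action of the mapping class group.

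\subsection*{Earlier work}

For \emph{complex} groups, a graded Verlinde formula was proposed by Gukov and Pei \cite{GP}, and proved by Andersen, Gukov and Pei \cite{AGP} and by Halpern-Leistner \cite{HL1}. Trapeznikova \cite{Tr} gives residue formulas for parabolic $\mathrm{SL}_2$- and $\mathrm{SL}_3$-Higgs bundles. Among real forms, Hausel, Mellit and Pei \cite{HMP} computed equivariant indices for $\mathrm U(1,1)$. Euler characteristics on general stacks of gauged maps are studied in \cite{HLH}, and sums of the above shape are familiar in gauge theory \cite{NS}.

We follow the plan of \cite{AGP,HL1}: compare the semistable locus with the whole stack, prove a vanishing theorem, and apply the index formula of Teleman and Woodward \cite{TW2}. For complex groups, the first step uses the holomorphic symplectic form, and the second a theorem of Frenkel and Teleman \cite{FT} about the adjoint representation. Neither is available for a real form. In the first step, we use instead the half-form twist of $\Spin^c$-quantisation, the quantisation used in \cite{Ho,Pa}. With this twist, the weight estimate we need comes down to the inequality $2g-2+n>0$. For the second step we prove a new vanishing theorem, Theorem \ref{thm van}. It builds on Teleman's Borel--Weil--Bott theory \cite{Te1}. The idea of localising such cohomology on powers of the curve occurs in \cite{FGT}.

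\subsection*{Outline of this paper}

In Section \ref{sec result} we define the quantisation of $M$ and state the result. In Section \ref{sec ss} we show that the stack of semistable Higgs bundles has the expected dimension, so that its cohomology lies in degrees $\geq0$. In Section \ref{sec QR} we identify this cohomology with the cohomology of a complex on the stack of $K_\C$-bundles. In Section \ref{sec van} we show that the latter lies in degrees $\leq0$. Both therefore lie in degree zero, and their dimension is an index, which we evaluate in Section \ref{sec Verlinde}.

\section{Quantisation of character varieties}\label{sec result}

\subsection{Discrete series of level $k$}

Let $G_\C$ be a simply connected simple complex Lie group with Lie algebra $\g$. Let $G$ be a connected finite cover of a noncompact real form of $G_\C$. Choose a maximal compact subgroup $K<G$ and a maximal torus $T<K$. Let $\theta$ be the Cartan involution, and $\g=\kk\oplus\p$ the \emph{complexified} Cartan decomposition.

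Let $\Pi$ be the cocharacter lattice of $T$, and $\torus:=\Pi\otimes\R$. We write $e(\xi):=\exp(2\pi i\xi)\in T$ for $\xi\in\torus$, and $t^\mu$ for the value of a weight $\mu$ at $t\in T$. Let $R_c^+$ be a set of positive roots of $\kk$, with half-sum $\rho_c$, and let $W_K$ be the Weyl group. Normalise the invariant form $(\cdot,\cdot)$ on $\g$ so that the Killing form is $2h^\vee(\cdot,\cdot)$, with $h^\vee$ the dual Coxeter number. We use it to identify $\torus^*$ with $\torus$. Fix an integer $k\geq0$, and set
\[
\ell:=k+h^\vee.
\]

Let $\Sigma$ be a compact connected Riemann surface of genus $g$, with canonical bundle $\Omega$ and distinct marked points $x_1,\dots,x_n$. We assume that $2g-2+n>0$. If $n>0$, we also assume that $\rank G=\rank K$, and denote the root system of $\g$ with respect to $T$ by $R$.

\begin{definition}
A \emph{discrete series parameter of level $k$} is an $R_c^+$-dominant weight $\lambda$ of $G_\C$ such that $0<|(\alpha,\lambda)|<\ell$ for all $\alpha\in R$.
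\end{definition}

Such a $\lambda$ is the Harish-Chandra parameter of a discrete series representation of $G$. It determines a positive system in $R$, with half-sum $\rho(\lambda)$. Let $R_n^+(\lambda)$ be the set of its noncompact roots, with half-sum $\rho_n(\lambda)$. The weight $\lambda-\rho(\lambda)$ is dominant of level at most $k$ for this positive system. Put
\begin{equation}\label{eq char}
\Theta_\lambda(t;q):=\sum_{w\in W_K}w\left(\frac{t^{\lambda+\rho_n(\lambda)-\rho_c}}{\prod_{\alpha\in R_c^+}(1-t^{-\alpha})\prod_{\beta\in R_n^+(\lambda)}(1-qt^\beta)}\right).
\end{equation}
At $q=1$, this is Harish-Chandra's character formula on $T$.

Fix parameters $\lambda_1,\dots,\lambda_n$ of level $k$. We would like to reduce at the conjugacy classes of the elements $e(\lambda_j/\ell)$. As is usual for singular reductions, we allow a small shift.

\begin{definition}\label{def shift}
A tuple $(\nu_1,\dots,\nu_n)$ of rational points of $\torus$ is \emph{admissible} if
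\begin{enumerate}
\item[(i)] for all $\alpha\in R$, the number $\alpha(\nu_j)$ has the sign of $(\alpha,\lambda_j)$, and $|\alpha(\nu_j)|<1$;
\item[(ii)] $|(\lambda_j-\ell\nu_j,\xi)|\leq\frac1{12}\sum_{\alpha\in R}|\alpha(\xi)|$ for all $\xi\in\torus$;
\item[(iii)] $\sum_j\sum_{\alpha\in U_j}\alpha(\nu_j)\notin\Z$, whenever $U_1,\dots,U_n\subset R$ are the sets of roots in the nilradicals of mutually conjugate proper parabolic subalgebras containing $\torus$.
\end{enumerate}
\end{definition}

The first two conditions hold near $(\lambda_j/\ell)_j$, and the third excludes a locally finite family of hyperplanes. So admissible tuples exist. If $n>0$ we fix one, and let $C_j$ in \eqref{eq M} be the conjugacy class of $e(\nu_j)$. If $n=0$, there is nothing to choose.

\subsection{Higgs bundles}\label{sec Higgs}

Let $B_K<K_\C$ be the Borel subgroup with roots $-R_c^+$. Let $\bb_j\subset\g$ be the Borel subalgebra whose roots are negative on $\lambda_j$. We denote by $\cB$ the smooth stack of $K_\C$-bundles $E\to\Sigma$ with reductions to $B_K$ at the marked points.

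Let $\cA\subset E(\g)$ be the sheaf of sections whose value at $x_j$ lies in $\bb_j$, for all $j$. It splits as $\cA=\cA_\kk\oplus\cP$, with $\cP\subset E(\p)$. A \emph{Higgs field} is a section $\varphi\in H^0(\Sigma,\cP^*\otimes\Omega)$. Consider the perfect complex
\[
\cN:=R\Gamma(\Sigma,\cP)[1]
\]
on $\cB$, which lies in degrees $-1$ and $0$. By Serre duality, the derived stack of Higgs bundles $(E,\varphi)$ is
\[
\cH:=\Spec_{\cB}\Sym\cN.
\]
It is quasi-smooth, with tangent complex
\begin{equation}\label{eq tangent}
\TT=R\Gamma\bigl(\Sigma,\ \cA_\kk\xrightarrow{\ad\varphi}\cP^*\otimes\Omega\bigr)[1].
\end{equation}
The group $\C^*$ acts on it by scaling $\varphi$.

Stability is most easily described on a cover. Choose $N\geq4$ such that $N\nu_j\in\Pi$ for all $j$. There is a finite Galois cover $\tS\to\Sigma$, with group $\Gamma$, branched to order $N$ at each $x_j$ and nowhere else. (If $n=0$, take $\tS=\Sigma$.) Pull $E$ back to $\tS$, and modify it at each point $\tilde x$ over $x_j$ by the cocharacter $N\nu_j$, so that the root line of $\alpha$ is twisted by $-N\alpha(\nu_j)\tilde x$. This gives a $\Gamma$-equivariant bundle $\tE$. The construction identifies $\cB$ with the stack of equivariant bundles of this local type, because the equivariant automorphisms over a formal disc form the Iwahori subgroup; see \cite{BS,TW1}. Then $\cA$ is the sheaf of invariant sections of $\tE(\g)$, and Higgs fields are the invariant sections of $\tE(\p)\otimes\Omega_{\tS}$.

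We call $(E,\varphi)$ \emph{semistable} if the Higgs vector bundle $(\tE(\g),\ad\varphi)$ is semistable. This defines an open substack $\Hss\subset\cH$. By nonabelian Hodge theory \cite{Hi,GGM,BGM}, its moduli space is homeomorphic to $M$, for a suitable orientation convention. We only use this fact to interpret our results. All proofs take place on $\cH$.

\subsection{$\Spin^c$-quantisation}

For a representation $V$ of $K_\C$, let $D(V):=\det R\Gamma(\Sigma,E(V))^{-1}$. Let $\cL$ be the pullback to $\Bun_{K_\C}$ of the positive generator of the Picard group of $\Bun_{G_\C}$, so that $\cL^{2h^\vee}\cong D(\g)$; see \cite{LS}. A weight $\mu$ and the reduction at $x_j$ define a line bundle $L_j(\mu)$ on $\cB$. The prequantum line bundle of Chern--Simons theory, at level $\ell$ and with weights $\lambda_j$, is
\[
L^\omega:=\cL^\ell\otimes\textstyle\bigotimes_jL_j(\lambda_j).
\]
By \eqref{eq tangent} and Serre duality, the canonical bundle of $\cH$ is
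\[
\det\TT^{-1}=\det R\Gamma(\Sigma,\cA)\otimes(\det\cN)^2.
\]
It has the square root $\mathcal K^{1/2}:=\cL^{-h^\vee}\otimes\bigotimes_jL_j(-\rho(\lambda_j))\otimes\det\cN$. We set
\begin{equation}\label{eq L}
L:=L^\omega\otimes\mathcal K^{1/2}=\cL^k\otimes\textstyle\bigotimes_jL_j\bigl(\lambda_j-\rho(\lambda_j)\bigr)\otimes\det\cN.
\end{equation}
The Dolbeault complex of $L$ belongs to the $\Spin^c$-structure with determinant line bundle $(L^\omega)^2$, as in \cite{Ho,Pa}.

Since $L$ is pulled back from $\cB$, it is $\C^*$-equivariant. A subscript $m$ will denote the part of a cohomology group that is homogeneous of degree $m$ in $\varphi$.

\begin{definition}
The \emph{quantisation} of $M$ is the series
\[
Q(M;q):=\sum_{m}q^m\sum_i(-1)^i\dim H^i(\Hss,L)_m.
\]
\end{definition}

A compact smooth component contributes a polynomial, whose value at $q=1$ is the index of its $\Spin^c$-Dirac operator.

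To quantise first and reduce afterwards is to take the gauge-invariant part of the cohomology of $L$ on the space of all pairs $(E,\varphi)$. As in \cite{Te2}, this means cohomology on the whole stack:
\[
H^i(\cH,L)_m=H^i(\cB,L\otimes\Sym^m\cN).
\]
The right-hand side involves only bundles for the group $K_\C$.

\subsection{The result}

Let $\Delta(\p)$ be the set of weights of $T$ in $\p$, counted with multiplicities. For $-1<q<1$, consider the real function
\[
W_q(\xi):=\frac\ell2(\xi,\xi)+\sum_{\beta\in\Delta(\p)}\Bigl(\frac14\beta(\xi)^2-\frac1{4\pi^2}\mathrm{Li}_2\bigl(qe^{2\pi i\beta(\xi)}\bigr)\Bigr)
\]
on $\torus$, where $\mathrm{Li}_2(z)=\sum_{s\geq1}z^s/s^2$. Its Hessian depends only on $t=e(\xi)$, and equals
\begin{equation}\label{eq Hess}
H_q(t)=\ell(\cdot,\cdot)+\frac12\sum_{\beta\in\Delta(\p)}\frac{1-q^2}{|1-qt^\beta|^2}\,\beta\otimes\beta.
\end{equation}
We compute its determinant in a basis of $\Pi$. Put $\Delta_K(t):=\prod_{\alpha\in R_c^+}(1-t^\alpha)$, and
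\[
F_q:=\{t=e(\xi)\in T;\ dW_q(\xi)\in\rho_c+\Pi^*,\ \Delta_K(t)\neq0\}.
\]

\begin{theorem}[Quantisation commutes with reduction for real character varieties]\label{thm main}
In the situation above, the following statements hold.
\begin{enumerate}
\item[(a)] The derived stack $\Hss$ is an ordinary stack. If $n>0$, it is a smooth Deligne--Mumford stack.
\item[(b)] For all $i$ and $m$, restriction is an isomorphism
\[
H^i(\cB,L\otimes\Sym^m\cN)\cong H^i(\Hss,L)_m.
\]
\item[(c)] These spaces are finite-dimensional, and they vanish for $i\neq0$.
\item[(d)] If $\pi_1(G)$ is torsion-free, then $Q(M;q)=\sum_m q^m\dim H^0(\Hss,L)_m$ converges for $-1<q<1$, the set $F_q$ is finite, and
\[
\boxed{Q(M;q)=\sum_{t\in F_q/W_K}\left(\frac{\det H_q(t)}{|\Delta_K(t)|^2\,\det_\p(1-qt)}\right)^{g-1}\prod_{j=1}^n\Theta_{\lambda_j}(t;q).}
\]
\end{enumerate}
\end{theorem}

By (b), the quantisation does not depend on the admissible shift. In the situation of (d), its graded dimension does not depend on the complex structure of $\Sigma$ either. The condition in (d) holds for the Hermitian real forms of $G_\C$, whose fundamental group is $\Z$, and for the universal covers of all other real forms. Setting $\p=0$ in the formula gives the usual Verlinde formula.

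\begin{example}
Let $G=\mathrm{SU}(1,1)$. Then $T=\mathrm U(1)$, the weights of $\p$ are $\pm2$, and $F_q$ is given by
\[
\chi(t):=t^{2\ell}\Bigl(\frac{t^2-q}{1-qt^2}\Bigr)^2=1.
\]
Take $n=0$. By Poisson summation, the formula in (d) is the sum over $d\in\Z$ of the constant terms of $\chi^{-d}H_q^g\,|1-qt^2|^{2-2g}$. For $d=g-1$, a residue at $t^2=1/q$ gives
\[
2^{2g}\,q^{(\ell+2)(g-1)}(1-q^2)^{3-3g}.
\]
This matches the $2^{2g}$ copies of Teichm\"uller space $\C^{3g-3}$ that occur in this degree \cite{Hi}.

Now take $g=0$, $\lambda_1=-a_1$, and $\lambda_j=a_j$ for $j\geq2$, with $0<a_j<\ell$ for all $j$. Suppose that $a_1-\sum_{j\geq2}a_j-(n-2)=2m$, for an integer $m\geq0$. On bundles of degree zero, $\cN=\C^{n-2}$ has weight $2$, and $L$ has weight $-2m$. The corresponding component of $M$ is a projective space $\mathbb P^{n-3}$, as in \cite{DT}. Its quantisation has dimension $\binom{m+n-3}{n-3}$. This is the multiplicity of the discrete series representation with parameter $a_1$ in the tensor product of those with parameters $a_2,\dots,a_n$.
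\end{example}

\section{The semistable locus}\label{sec ss}

In this section we prove part (a) of Theorem \ref{thm main}. For a semistable pair $(E,\varphi)$, let $\mathbf H^i$ be the $\Gamma$-invariant hypercohomology of the complex
\[
\tE(\g)\xrightarrow{\ad\varphi}\tE(\g)\otimes\Omega_{\tS}.
\]
The involution $(\theta,-\theta)$ splits it as $\mathbf H^i_+\oplus\mathbf H^i_-$, and $H^{i-1}(\TT)=\mathbf H^i_+$. Serre duality pairs $\mathbf H^i_+$ with $\mathbf H^{2-i}_-$. In particular, the obstruction space $\mathbf H^2_+$ is dual to $\mathbf H^0_-$.

\subsection{Punctured surfaces}

\begin{lemma}
If $n>0$, then $\mathbf H^0=0$. Hence $\Hss$ is smooth, with finite stabilisers.
\end{lemma}

\begin{proof}
Suppose that $s\in\mathbf H^0$ is nonzero. Then $\ad s$ is an endomorphism of $(\tE(\g),\ad\varphi)$, and its eigenvalues are constant. Semistable Higgs bundles of degree zero form an abelian category, in which subobjects are subbundles of degree zero.

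If $\ad s$ has a nonzero eigenvalue, choose a real linear function on $\C$ that vanishes on none of the nonzero eigenvalues. Let $\mathcal U$ be the sum of the generalised eigenbundles for the eigenvalues on which it is positive. If $\ad s$ is nilpotent, consider its Jacobson--Morozov filtration. This is built from kernels and images of powers of $\ad s$ by sums and intersections. Let $\mathcal U$ be the step that is fibrewise the nilradical of the Jacobson--Morozov parabolic.

In both cases, $\mathcal U$ is a $\Gamma$-invariant subbundle of degree zero, whose fibres are nilradicals of conjugate proper parabolic subalgebras. Its fibre at a point over $x_j$ is stable under the regular element $e(\nu_j)$. So it is the sum of the root spaces for a set $U_j$ as in Definition \ref{def shift}. The degree of the equivariant line bundle $\det\mathcal U$ satisfies
\[
\deg\mathcal U/|\Gamma|\equiv-\sum_j\sum_{\alpha\in U_j}\alpha(\nu_j)\pmod\Z.
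\]
This contradicts condition (iii).
\end{proof}

\subsection{Closed surfaces}

A quasi-smooth derived stack is an ordinary stack if the dimension of its truncation equals its virtual dimension. For $n=0$, we check this with the following criterion.

\begin{lemma}\label{lem quad}
Let $X\mapsto\mu_X$ be a linear map from a complex vector space $A$ to the quadratic forms on a complex vector space $V$, both finite-dimensional. Suppose that $\dim\{X;\ \rank\mu_X=r\}\leq r/2$ for all $r$. Then the common zero set of the $\mu_X$ has codimension $\dim A$.
\end{lemma}

\begin{proof}
After spreading out, we may count points over finite fields of large characteristic. Consider such a field with $s$ elements, and a nontrivial additive character $\psi$. The number of common zeros is $s^{-\dim A}\sum_X\sum_v\psi(\mu_X(v))$. The inner Gauss sum has absolute value $s^{\dim V-\frac12\rank\mu_X}$. So the total is $O(s^{\dim V-\dim A})$, and the claim follows from the Lang--Weil estimates.
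\end{proof}

\begin{lemma}
If $n=0$, so that $g\geq2$, then $\Hss$ has the expected dimension.
\end{lemma}

\begin{proof}
Every semistable pair degenerates to a polystable one, whose adjoint Higgs bundle is polystable \cite{GGM}. By semicontinuity of local dimension, it suffices to work at such a pair. Then $\af:=\mathbf H^0=\af_+\oplus\af_-$, evaluated at a point of $\Sigma$, is a $\theta$-stable reductive algebraic subalgebra of $\g$.

The deformation space is the zero set of a map $\mathbf H^1_+\to\mathbf H^2_+=\af_-^*$ with leading term $\frac12[v,v]$. It is enough to show that these leading terms cut out a set of codimension $\dim\af_-$. For $X\in\af_-$, the quadratic form $\mu_X(v)=\langle X,[v,v]\rangle$ has the same rank as the map $\ad X:\mathbf H^1_+\to\mathbf H^1_-$.

Let $X=X_s+X_n$ be the Jordan decomposition, and write
\[
d_1:=\dim\g/\g^{X_s},\qquad d_2:=\dim\af/\af^{X_s},\qquad d_3:=\dim[X_n,\af^{X_s}].
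\]
The image of $\ad X_s$ is a direct summand of $E(\g)$ of rank $d_1$. Its $\mathbf H^0$ and $\mathbf H^2$ have dimension $d_2$. By Riemann--Roch, its $\mathbf H^1$ has dimension $(2g-2)d_1+2d_2$. There $\ad X$ is invertible, and interchanges the two eigenspaces of the involution. So this summand contributes $(g-1)d_1+d_2$ to the rank.

The trivial Higgs bundle $\af^{X_s}\otimes\cO$ is a direct summand of the kernel of $\ad X_s$. Its $\mathbf H^1_+$ is
\[
\bigl(\af_+^{X_s}\otimes H^1(\Sigma,\cO)\bigr)\oplus\bigl(\af_-^{X_s}\otimes H^0(\Sigma,\Omega)\bigr),
\]
which contributes $gd_3$. Hence $\rank\mu_X\geq d_1+d_2+d_3$.

We now use the results of Kostant and Rallis \cite{KR} on the orbits in $\af_-$ of the connected group with Lie algebra $\af_+$. Up to conjugacy, $X_s$ lies in a fixed Cartan subspace. There are then finitely many possibilities for $\g^{X_s}$, and for each of these, finitely many orbits of $X_n$. For given $\g^{X_s}$, the element $X_s$ lies in the centre of this Levi subalgebra, whose dimension is at most $d_1/2$. The orbit of $X$ has dimension $\frac12\dim[X,\af]=\frac12(d_2+d_3)$. So $\af_-$ is a finite union of sets on which the $d_i$ are constant, each of dimension at most $\frac12(d_1+d_2+d_3)$. Lemma \ref{lem quad} applies.
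\end{proof}

\section{Quantisation commutes with reduction}\label{sec QR}

In this section we prove part (b) of Theorem \ref{thm main}.

\subsection{The unstable strata}

Let $\Theta:=\mathbb A^1/\C^*$. A \emph{$\Theta$-stratum} in a stack $\mathcal X$ is a union $S$ of components of the stack of maps $f:\Theta\to\mathcal X$, on which $f\mapsto f(1)$ is a closed immersion. For a derived stack, this condition depends only on the truncation. The point $f(0)$ comes with a one-parameter group of automorphisms. We normalise its weights so that the tangent complex of $S$ at $f(0)$ is the part $\TT_{\geq0}$ of the tangent complex of $\mathcal X$. We use the following theorem of Halpern-Leistner \cite{HL2}, which extends a result of Teleman \cite{Te2} to derived stacks.

\begin{theorem}\label{thm HL}
Let $\mathcal X$ be a quasi-smooth derived algebraic stack over $\C$ with affine diagonal, let $S$ be a $\Theta$-stratum of finite type, and let $L$ be a line bundle. Suppose that $L\otimes\det\TT_{<0}$ has negative weight at $f(0)$, for all $f\in S$. Then $R\Gamma(\mathcal X,L)\to R\Gamma(\mathcal X\setminus S,L)$ is an isomorphism.
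\end{theorem}

The reason is that local cohomology along $S$ is filtered by complexes with the weights of $L\otimes\det\TT_{<0}\otimes\Sym\TT_{<0}$, and complexes of negative weight have no cohomology on $S$.

The strata we need come from the Harder--Narasimhan filtration of the adjoint bundle, as in Atiyah and Bott \cite{AB}.

\begin{lemma}\label{lem HN}
There are $\C^*$-invariant open substacks $\Hss=\cH_0\subset\cH_1\subset\cdots$ with union $\cH$, such that $\cH_i\setminus\cH_{i-1}$ is a $\Theta$-stratum of finite type in $\cH_i$. At each point $f(0)$ of such a stratum, the weight decomposition $\tE(\g)=\bigoplus_w\tE(\g)_w$ is nontrivial, and the slope of $\tE(\g)_w$ is $w/c$, for a constant $c>0$.
\end{lemma}

\begin{proof}
The Harder--Narasimhan polygon of a Higgs vector bundle on $\tS$ is upper semicontinuous. Families with a relative Harder--Narasimhan filtration of type $\tau$ form a locally closed substack of finite type \cite{GN,HHJ}. List the polygons of rank $\dim\g$ and degree zero as $\tau_0,\tau_1,\dots$, compatibly with their partial order. Let $\cH_i$ be the locus where the polygon of $(\tE(\g),\ad\varphi)$ is one of $\tau_0,\dots,\tau_i$. Let $S_i\subset\cH_i$ be the preimage of the substack of type $\tau_i$. It is closed and of finite type. Fix a sufficiently divisible integer $c>0$.

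Given a family in $S_i$, index its Harder--Narasimhan filtration by $c$ times the slopes. By uniqueness, the filtration is preserved by $\Gamma$ and $\theta$, and it is self-dual for the Killing form. Tensor products of semistable Higgs bundles are semistable \cite{Si}. Moreover, there are no nonzero maps from a semistable Higgs bundle to one of smaller slope, also in families. Hence the filtration is compatible with the Lie bracket.

Its Rees construction is therefore an equivariant bundle of Lie algebras over $\tS\times\Theta$, with an involution and a Higgs field. The fibres have nondegenerate Killing forms. So the Higgs field acts by inner derivations, and by rigidity we have a torsor for $\Aut(\g,\theta)$. The map $K_\C\to\Aut(\g,\theta)$ has finite kernel, and image of finite index. By divisibility of $c$, the cocharacters that occur lift to $K_\C$. So the filtration comes from a unique filtration of the given $K_\C$-bundle, and we obtain a family of maps $\Theta\to\cH_i$.

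Conversely, consider the maps $f:\Theta\to\cH_i$ whose graded adjoint bundles have these weights, ranks and degrees. They form a union of components. For such an $f$, the polygon of $f(0)$ lies on or above $\tau_i$, and hence equals $\tau_i$. So the graded pieces are semistable, and $f$ is the Harder--Narasimhan filtration of $f(1)$. The two constructions are mutually inverse.
\end{proof}

\subsection{The weight estimate}

\begin{lemma}\label{lem weight}
At every point $f(0)$ as in Lemma \ref{lem HN}, the weight of $L\otimes\det\TT_{<0}$ is negative.
\end{lemma}

\begin{proof}
Let $r_w$ and $d_w$ be the rank and degree of $E(\g)_w$. Then $r_{-w}=r_w$ and $d_{-w}=-d_w$. Through the reduction at $x_j$, the one-parameter group defines a cocharacter $\xi_j\in\Pi$. Put $\sigma:=\sum_{w>0}wr_w>0$. Then $\sum_{\alpha\in R}|\alpha(\xi_j)|=2\sigma$ for each $j$.

\emph{Step 1: the prequantum line bundle.} By the construction of $\tE$,
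\[
\delta_w:=\frac{\deg\tE(\g)_w}{|\Gamma|}=d_w-\sum_j\sum_{\alpha(\xi_j)=w}\alpha(\nu_j).
\]
The weight of $D(\g)$ is $-\sum_wwd_w$, and $\sum_\alpha\alpha(\xi_j)\alpha(\nu_j)=2h^\vee(\nu_j,\xi_j)$. Therefore
\[
\wt L^\omega=-\frac{\ell}{2h^\vee}\sum_ww\delta_w+\sum_j(\lambda_j-\ell\nu_j,\xi_j)<\frac{n\sigma}6.
\]
Here we used that $\sum_ww\delta_w>0$ by Lemma \ref{lem HN}, and condition (ii) of Definition \ref{def shift}.

\emph{Step 2: the half-form twist.} Let $v_w$ be the virtual dimension of $\TT_w$. By \eqref{eq tangent} and Serre duality, $v_w=-\chi((\cA_\kk)_w)-\chi(\cP_{-w})$. For $w\neq0$, the subsheaf $\cA_w\oplus\cA_{-w}$ of $E(\g)_w\oplus E(\g)_{-w}$ has colength $r_w$ at each marked point, since $\bb_j$ contains one root from each pair $\pm\alpha$. In the Riemann--Roch formula the degrees $d_{\pm w}$ cancel, and we get
\[
v_w+v_{-w}=-\chi(\cA_w\oplus\cA_{-w})=(2g-2+n)r_w.
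\]
Hence
\[
\wt\bigl(\mathcal K^{1/2}\otimes\det\TT_{<0}\bigr)=-\frac12\sum_wwv_w+\sum_{w<0}wv_w=-\frac12(2g-2+n)\sigma.
\]
Since $2g-2+n>0$, we have $2g-2+n\geq n/3$. So the sum of the two weights is negative.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm main}(b).} Apply Theorem \ref{thm HL} to the stacks $\cH_i/\C^*$, and to $L$ twisted by a character of the scaling group. The twist does not affect Lemma \ref{lem weight}. So all maps $R\Gamma(\cH_i,L)_m\to R\Gamma(\cH_{i-1},L)_m$ are isomorphisms. The derived inverse limit of this system is $R\Gamma(\cH,L)_m$. \hfill$\square$

\section{The vanishing theorem}\label{sec van}

\begin{theorem}\label{thm van}
For all $m\geq0$ and $i>0$, we have $H^i(\cB,L\otimes\Sym^m\cN)=0$.
\end{theorem}

We will write this cohomology as that of a complex on the symmetric power $\Sigma^{(m)}$, shifted by $m$. The theorem follows if the $j$-th cohomology sheaf of that complex is supported in codimension at least $j$. So we must show that $r$ points colliding at a marked point contribute at most $r$ to the cohomological degree, and that $r$ points colliding elsewhere contribute at most $r-1$.

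\subsection{Line bundles on stacks of bundles}

The \emph{level} of $D(V)$ is the quadratic form $\Tr_V$ on $\torus$, and levels of products and roots of line bundles are defined by additivity. By \eqref{eq L},
\begin{equation}\label{eq L0}
L=L_0\otimes\textstyle\bigotimes_jL_j\bigl(\lambda_j+\rho_n(\lambda_j)-\rho_c\bigr),\qquad L_0:=\cL^k\otimes D(\p).
\end{equation}
The level of $L_0$ is $k(\cdot,\cdot)+\Tr_\p$. Its \emph{shifted level}, obtained by adding $\frac12\Tr_\kk$, is
\begin{equation}\label{eq shifted}
B=\ell(\cdot,\cdot)+\tfrac12\Tr_\p\ \geq\ \tfrac12\Tr_\g.
\end{equation}

Let $Y\subset\Sigma$ be a nonempty finite set containing the marked points, and let $\cB_Y$ be the stack of $K_\C$-bundles with Borel reductions at $Y$. Pulling back along the flag bundle $\cB_Y\to\cB$ does not change cohomology. Let $K'$ be the simply connected cover of the derived group of $K_\C$, and let $\Fl=\bigcup_wX_w$ be its affine flag variety, the union of its Schubert varieties. Modifying a bundle at $y\in Y$ gives a map $\Fl\to\cB_Y$. A line bundle on $\cB_Y$ is \emph{dominant} if its pullbacks along all these maps have nonnegative degree on the Schubert curves.

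We define cohomology on $\Fl$ as the inverse limit of cohomology on the $X_w$. Likewise, the cohomology of an inverse system of bundles will mean the inverse limit of their cohomology. All inverse systems below consist of finite-dimensional spaces, so taking limits is exact.

We use three known results.
\begin{itemize}
\item[(F)] \cite[Section 1]{TW2}. Let a line bundle on $\Bun_{K_\C}$ have positive definite shifted level. Its tensor product with finitely many evaluation bundles $E_y(V)$ and index complexes $R\Gamma(\Sigma,E(V))$ has finite-dimensional total cohomology.
\item[(V)] \cite{Te1}, \cite[Section 9]{Te2}. For a simply connected semisimple group, dominant line bundles on the stack of bundles with Borel reductions at $Y$ have no higher cohomology.
\item[(B)] The Borel--Weil--Bott theorem of Kumar and Mathieu \cite[Chapter 8]{Ku}. Consider a line bundle on $\Fl$ of nonnegative level and weight $\tau$. If $\tau+\rho_c$ lies on an affine wall for the shifted level, its cohomology vanishes. Otherwise it lies in one degree, the number of walls separating $\tau+\rho_c$ from the fundamental alcove. There it equals $H^0$ of a dominant line bundle, which is dual to an irreducible integrable module.
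\end{itemize}
By pushing forward along flag bundles, (F) gives finite-dimensionality of all the spaces on $\cB$ and $\cB_Y$ that we use, before limits are taken.

\begin{lemma}\label{lem dom}
Let $L'$ be a twist of $L_0$ by weights at the points of $Y$. If $L'$ is dominant, then $H^i(\cB_Y,L')=0$ for $i>0$.
\end{lemma}

\begin{proof}
The normaliser of the Iwahori subgroup in the loop group of $K_\C$ acts on $\cB_Y$, by modification at one point of $Y$. It permutes the components transitively, and preserves the class of line bundles in the statement. So we may work on the neutral component.

Let $Z$ be the connected centre of $K_\C$, and $F$ the finite kernel of $Z\times K'\to K_\C$. Let $\cB'_Y$ be the analogue of $\cB_Y$ for $K'$. Then $\Bun_Z^0\times\cB'_Y$ is a torsor under $\Bun_F$ over the neutral component. So the cohomology of $L'$ is a direct summand of that of its pullback. Since the Picard group of $\cB'_Y$ is discrete \cite{LS}, this pullback is an exterior product. Its second factor is dominant, so (V) applies to it. The stack $\Bun_Z^0$ is the product of $BZ$ and an abelian variety. The first factor is ample on that variety, because $\Tr_\p$ is positive definite. So it has no higher cohomology either.
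\end{proof}

\subsection{From local to global}

Let $I$ be the Iwahori subgroup of $K_\C[[z]]$ at a point $y\in Y$. A finite-dimensional representation $U$ of $I$ defines vector bundles on $\cB_Y$ and on $\Fl$, which we also denote by $U$. Let $L_y$ be the pullback of $L$ to $\Fl$. We say that $U$, or an inverse system of such representations, has \emph{amplitude at most $a$} at $y$ if $H^j(\Fl,L_y\otimes U)=0$ for all $j>a$. The next lemma is a form of the factorisation argument of \cite{Te1}.

\begin{lemma}\label{lem fact}
Suppose that $U_y$ has amplitude at most $a_y$ at $y$, for each $y\in Y$. Then
\[
H^j\bigl(\cB_Y,L\otimes\textstyle\bigotimes_yU_y\bigr)=0\qquad\text{for }j>\sum_ya_y.
\]
\end{lemma}

\begin{proof}
If every $U_y$ is a character with $L_y\otimes U_y$ dominant, and all $a_y$ are zero, this is Lemma \ref{lem dom}. We remove that restriction one point at a time.

Fix $y$, and the representations at the other points, and put $b:=\sum_{y'\neq y}a_{y'}$. The loop group at $y$ acts on the stack of bundles trivialised on the formal disc at $y$, and a central extension of it acts on $L_0$ \cite{LS}. Let $\widehat I$ be the resulting extension of $I$. We absorb $L$ into the representation at $y$. Then the cohomology in question is a cohomological functor $\Phi^j(U)$ of a representation $U$ of $\widehat I$ with a fixed central character. It extends to inverse systems, that is, to pro-finite-dimensional representations. By induction, $\Phi^p(\mu)=0$ for $p>b$ and all dominant characters $\mu$.

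Consider the Hecke stack of pairs of points of $\cB_Y$ that are identified away from $y$, in relative position at most $w$. Both of its projections to $\cB_Y$ are fibrations in Schubert varieties. Pull the bundle defined by $U$ back along one projection. This does not change its cohomology, since $R\Gamma(X_w,\cO)=\C$ for every Schubert variety. Pushing it forward along the other projection gives a spectral sequence
\[
\Phi^p\bigl(H^{p'}(X_w,U)\bigr)\Longrightarrow\Phi^{p+p'}(U).
\]
In the limit over $w$, we obtain
\begin{equation}\label{eq ss}
\Phi^p\bigl(H^{p'}(\Fl,U)\bigr)\Longrightarrow\Phi^{p+p'}(U).
\end{equation}

For a dominant character $\mu$, this shows that $\Phi^p(H^0(\Fl,\mu))=\Phi^p(\mu)=0$ if $p>b$. Any finite-dimensional $U$ is filtered by characters. By (B) and the long exact sequence, each $H^{p'}(\Fl,U)$ then has a finite filtration whose quotients are of the form $H^0(\Fl,\mu)$, with $\mu$ dominant. So the terms of \eqref{eq ss} with $p>b$ vanish. This remains true for inverse systems, on passing to the limit. For the given $U_y$, the terms with $p'>a_y$ vanish by assumption. Hence $\Phi^j(U_y)=0$ for $j>a_y+b$.
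\end{proof}

Let $P_y\subset\p((z))$ be the lattice that defines $\cP$ near $y$. It is $\p[[z]]$ if $y$ is not marked, and $\{X\in\p[[z]];\ X(0)\in\bb_j\}$ if $y=x_j$. We write $\bigwedge^rP_y$ for the inverse system of representations $\bigwedge^r(P_y/z^dP_y)$ of $I$.

\subsection{Collisions at a marked point}

\begin{lemma}\label{lem marked}
For all $y\in Y$ and $r\geq0$, the system $\bigwedge^rP_y$ has amplitude at most $r$.
\end{lemma}

\begin{proof}
Let $Z\to X_w$ be a Bott--Samelson resolution. Pulling back to $Z$ preserves the cohomology of vector bundles. The anticanonical class of $Z$ is the sum of a nef class and the boundary $\sum_iZ_i$, which has simple normal crossings \cite[Chapter 8]{Ku}. Since $Z$ is an iterated $\mathbb P^1$-bundle, and the $Z_i$ come from sections of its stages, some divisor $\sum_ic_iZ_i$ with all $c_i>0$ is ample. As in \cite{AS}, put $\Delta:=\sum_i(1-\varepsilon c_i)Z_i$, for a small rational $\varepsilon>0$. Then $-K_Z-\Delta$ is ample.

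On $Z$, the translates of $P_y$ form a family $P$ of lattices in $\p((z))$. For large $d$, they lie between $z^d\p[[z]]$ and $z^{-d}\p[[z]]$. This gives an exact sequence of vector bundles
\[
0\to P_d\to V\otimes\cO_Z\to F\to0,
\]
where $P_d=P/z^d\p[[z]]$ and $V=z^{-d}\p[[z]]/z^d\p[[z]]$. The system $(P_d)$ is cofinal with $(P/z^dP)$. By the definition of $\cN$, the pullback of $\det\cN$ to $Z$ is $\det F$. The product of the other factors in \eqref{eq L} is pulled back from a dominant line bundle on the affine flag variety of $G_\C$. So $L_y=A\otimes\det F$, with $A$ nef.

Let $\pi:\mathbb P(F)\to Z$ be the bundle of one-dimensional quotients. Its tautological class $h$ is nef, because $F$ is globally generated. For $s\geq0$, the class
\[
sh+\pi^*L_y-K_{\mathbb P(F)}-\pi^*\Delta=(s+\rank F)h+\pi^*(A-K_Z-\Delta)
\]
is ample. By the Kawamata--Viehweg theorem, $L_y\otimes\Sym^sF$ has no higher cohomology. The exact sequence
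\[
0\to\textstyle\bigwedge^rP_d\to\bigwedge^rV\otimes\cO_Z\to\bigwedge^{r-1}V\otimes F\to\cdots\to\Sym^rF\to0
\]
now shows that $H^j(Z,L_y\otimes\bigwedge^rP_d)=0$ for $j>r$. Take the limit over $d$ and $w$.
\end{proof}

\subsection{Collisions elsewhere}

At an unmarked point, we need to gain one degree. We do so by counting walls.

\begin{lemma}\label{lem walls}
Consider an irreducible root system, with long roots of squared length $2$, dual Coxeter number $h$, and half-sum of positive roots $\rho$. Let $\kappa\geq h$ be an integer, and let $\tau$ be a dominant weight with $(\tau+\rho,\alpha)\notin\kappa\Z$ for all roots $\alpha$. Then
\[
\sum_{\alpha>0}\Bigl\lfloor\frac{(\tau+\rho,\alpha)}\kappa\Bigr\rfloor\leq\frac{(\tau,2\rho)}\kappa.
\]
\end{lemma}

\begin{proof}
Let $f_\alpha\in(0,\kappa)$ be the remainder of $(\tau+\rho,\alpha)$ modulo $\kappa$. We must show that $\sum_{\alpha>0}f_\alpha\geq(\rho,2\rho)$.

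There are a Weyl group element $w$ and a dominant weight $\mu$ of level at most $\kappa-h$, such that $w(\tau+\rho)\equiv\mu+\rho$ modulo $\kappa$ times the coroot lattice. For $\alpha>0$, let $\alpha'$ be the positive root among $\pm w\alpha$. If $\alpha'=w\alpha$, then $f_\alpha=(\mu+\rho,\alpha')\geq(\rho,\alpha')$. If $\alpha'=-w\alpha$, then $f_\alpha=\kappa-(\mu+\rho,\alpha')\geq h-(\rho,\alpha')$.

Let $S$ be the set of roots $\alpha'$ of the second kind. Their sum is $\gamma:=\rho-w\rho$, and $2(\rho,\gamma)=|\gamma|^2$. So
\[
\sum_{\alpha>0}f_\alpha\geq(\rho,2\rho)+h|S|-|\gamma|^2.
\]
Now $\sum_{\alpha>0}(\alpha,\gamma)^2=h|\gamma|^2$. By the Cauchy--Schwarz inequality,
\[
|\gamma|^4=\Bigl(\sum_{\alpha\in S}(\alpha,\gamma)\Bigr)^2\leq|S|\,h\,|\gamma|^2.
\]
Hence $|\gamma|^2\leq h|S|$.
\end{proof}

\begin{lemma}\label{lem unmarked}
If $y$ is not a marked point and $r\geq1$, then $\bigwedge^rP_y$ has amplitude at most $r-1$.
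\end{lemma}

\begin{proof}
The representation $\bigwedge^r(\p[[z]]/z^d\p[[z]])$ is filtered by irreducible representations $V_\tau$ of $K_\C$ that occur in $\p^{\otimes r}$. Since $L_y$ is pulled back from the affine Grassmannian, $L_y\otimes V_\tau$ has the same cohomology as the twist of $L_y$ by the highest weight $\tau$.

Let $\kk_i$ be the simple ideals of $\kk$, with forms $(\cdot,\cdot)_i$ and half-sums $\rho_i$ as in Lemma \ref{lem walls}. Let the Killing form of $\g$ restrict to $b_i(\cdot,\cdot)_i$, and the shifted level $B$ to $\kappa_i(\cdot,\cdot)_i$. Then $\kappa_i\geq b_i/2$, by \eqref{eq shifted}. By (B) and Lemma \ref{lem walls}, the cohomology of $L_y\otimes V_\tau$ vanishes in degrees above
\[
s(\tau):=\sum_i(\tau,2\rho_i)_i/\kappa_i.
\]
The function $s$ is linear, and positive on positive roots, and $\tau$ is a sum of $r$ weights of $\p$. So it suffices to show that $s(\beta)<1$ for every highest weight $\beta$ of $\p$.

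Let $C$ be the Casimir element of $\kk$ with respect to the Killing form $\Tr_\g$. For $X\in\p$, the map $\ad X$ interchanges $\kk$ and $\p$. Hence
\[
\Tr_\g(\ad X\ad X)=2\Tr_\kk(\ad X\ad X)=2\Tr_\g(\ad(CX)\ad X).
\]
So $C$ acts on $\p$ as $\frac12$. In terms of a highest weight $\beta$, this says that
\[
\|\beta\|^2+\sum_i(\beta,2\rho_i)_i/b_i=\tfrac12,
\]
where the norm is defined by the Killing form. In particular $\beta\neq0$. All terms are nonnegative, and therefore $s(\beta)\leq2\sum_i(\beta,2\rho_i)_i/b_i<1$.
\end{proof}

\subsection{Proof of the vanishing theorem}

\noindent\emph{Proof of Theorem \ref{thm van}.} Let $\cC$ be the quasi-coherent derived pushforward of $L\otimes\cP^{\boxtimes m}$ along $\cB\times\Sigma^m\to\Sigma^m$. For every perfect complex $\mathcal F$ on $\Sigma^m$, adjunction gives
\begin{equation}\label{eq adj}
R\Gamma(\Sigma^m,\cC\otimes\mathcal F)=R\Gamma(\cB\times\Sigma^m,L\otimes\cP^{\boxtimes m}\otimes\mathcal F).
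\end{equation}
By (F), this has finite-dimensional total cohomology if $\mathcal F$ is an exterior product of line bundles. Such products generate the perfect complexes. Because $\Sigma^m$ is smooth and projective, it follows that $\cC$ is perfect \cite[Section 2]{TV}.

Push $\cC$ forward to the symmetric power $\Sigma^{(m)}$, and let $\cC_m$ be the summand on which the symmetric group acts by the sign character. Since $\cN=R\Gamma(\Sigma,\cP)[1]$, the K\"unneth formula gives
\begin{equation}\label{eq sym}
H^i(\cB,L\otimes\Sym^m\cN)=H^{i+m}(\Sigma^{(m)},\cC_m).
\end{equation}

Let $D=\sum_yr_yy$ be a point of $\Sigma^{(m)}$, and choose $Y$ containing its support. At a point of $\Sigma^m$ over $D$, apply \eqref{eq adj} to $\mathcal F=\cO/(z_1^d,\dots,z_m^d)$. Take the sign part for the stabiliser of that point, and let $d\to\infty$. We find that the completed stalk at $D$ of the $j$-th cohomology sheaf of $\cC_m$ is
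\[
H^j\bigl(\cB_Y,\ L\otimes\textstyle\bigotimes_{y\in Y}\bigwedge^{r_y}P_y\bigr).
\]
Let $u(D)$ be the number of distinct unmarked points in $D$. By Lemmas \ref{lem fact}, \ref{lem marked} and \ref{lem unmarked}, this stalk vanishes if $j>m-u(D)$.

So the $j$-th cohomology sheaf of $\cC_m$ is supported on the set $\{D;\ u(D)\leq m-j\}$, whose dimension is at most $m-j$. It therefore has no cohomology above degree $m-j$. Hence $\cC_m$ has no hypercohomology above degree $m$, and \eqref{eq sym} completes the proof. \hfill$\square$

\medskip
\noindent\emph{Proof of Theorem \ref{thm main}(c).} The left-hand side of the isomorphism in (b) is finite-dimensional by (F), and vanishes for $i>0$ by Theorem \ref{thm van}. By (a), the right-hand side is the cohomology of a line bundle on an ordinary stack, so it vanishes for $i<0$. \hfill$\square$

\section{The Verlinde formula}\label{sec Verlinde}

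\subsection{The index formula of Teleman and Woodward}

For a virtual representation $V$ of $K$, write $E_\Sigma(V):=R\Gamma(\Sigma,E(V)\otimes\Omega^{1/2})$, and let $\chi_V$ be the character of $V$. In our normalisation, the index formula for even classes \cite[Section 2]{TW2} reads as follows.

\begin{theorem}\label{thm TW}
Suppose that $\pi_1(K)$ is torsion-free. Let $L_0$ be a line bundle on $\Bun_{K_\C}$, a power of which is a product of determinants of index complexes $E_\Sigma(V)$, with positive definite shifted level $B$. Let $U,V_1,V_2,\dots$ be virtual representations, let $\tau_1,\tau_2,\dots$ be formal variables, and put
\[
W(\xi):=\tfrac12B(\xi,\xi)+\frac1{4\pi^2}\sum_s\tau_s\,\chi_{V_s}(e(\xi)).
\]
Then the index of $L_0\otimes\exp\bigl(\sum_s\tau_sE_\Sigma(V_s)\bigr)\otimes E_x(U)$ equals
\[
\sum_t\left(\frac{\det\Hess W(\xi)}{\Delta_K(t)\Delta_K(t^{-1})}\right)^{g-1}\chi_U(t).
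\]
The sum runs over the $W_K$-orbits of formal solutions $t=e(\xi)$ of $dW(\xi)\in\rho_c+\Pi^*$ that are regular at $\tau=0$.
\end{theorem}

The index depends only on the class in topological $K$-theory. There the Adams operations satisfy $\psi^sE_\Sigma(V)=\frac1sE_\Sigma(\psi^sV)$; see \cite{TW2}. We use this identity in the same way as \cite{AGP,HL1}.

\subsection{Proof of the formula}

\noindent\emph{Proof of Theorem \ref{thm main}(d).} By (b), $Q(M;q)$ is the index on $\cB$ of
\[
L\otimes\sum_mq^m\Sym^m\cN=L\otimes\exp\Bigl(\sum_{s\geq1}\frac{q^s}s\psi^s\cN\Bigr).
\]
By the definition of $\cP$, we have in topological $K$-theory
\[
\cN=-E_\Sigma(\p)+(g-1)E_x(\p)+\sum_j\sum_{\beta\in R_n^+(\lambda_j)}L_j(\beta).
\]
The first term contributes the factor $\exp\bigl(-\sum_sq^ss^{-2}E_\Sigma(\psi^s\p)\bigr)$. The second contributes the evaluation class with character $\det_\p(1-qt)^{1-g}$. We combine the terms at $x_j$ with the line bundle at $x_j$ in \eqref{eq L0}, and push forward along the flag bundle $\cB\to\Bun_{K_\C}$. By Weyl's character formula, this gives the evaluation class with character \eqref{eq char}.

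Now apply Theorem \ref{thm TW}, with $V_s=\psi^s\p$ and $\tau_s=-q^s/s^2$. By \eqref{eq shifted}, the function $W$ becomes $W_q$. This proves the formula as an identity of formal power series in $q$.

It remains to prove that it holds for $-1<q<1$. For such $q$, the map $dW_q$ descends to a $W_K$-equivariant map $T\to\torus^*/\Pi^*$. Its derivative \eqref{eq Hess} is positive definite, so it is a finite covering. The preimages of the $W_K$-fixed point $\rho_c$ therefore form finitely many disjoint real analytic curves, parametrised by $q\in(-1,1)$. The stabiliser in $W_K$ is constant along each curve. Since $\pi_1(K)$ is torsion-free, a point $t\in T$ has trivial stabiliser exactly when $\Delta_K(t)\neq0$.

So the right-hand side of the formula is real analytic on $(-1,1)$, with Taylor series $Q(M;q)$ at $0$. By (c), the coefficients of this series are nonnegative. By Pringsheim's theorem, its radius of convergence, if finite, is a singular point of its sum. That radius is therefore at least $1$, and the two sides agree on $(-1,1)$. \hfill$\square$

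\subsection*{Assumptions and notation}

\begin{itemize}
\item $G$: a connected finite cover of a noncompact real form of a simply connected simple complex group. We assume $\rank G=\rank K$ only if $n>0$, and that $\pi_1(G)$ is torsion-free only in Theorem \ref{thm main}(d).
\item $g$, $n$: the genus and the number of marked points, with $2g-2+n>0$.
\item $k\geq0$: the level, and $\ell=k+h^\vee$.
\item $\cB$, $\cH$, $\Hss$: the stacks of parabolic $K_\C$-bundles, of Higgs bundles, and of semistable Higgs bundles.
\item $\cN=R\Gamma(\Sigma,\cP)[1]$: the complex dual to the Higgs fields. Symmetric powers of complexes are derived.
\item $L=L^\omega\otimes\mathcal K^{1/2}$: the line bundle that defines the $\Spin^c$-quantisation.
\end{itemize}

\end{document}
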